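# Hindman's theorem is equivalent to $\mathsf{ACA}_0^+$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Hindman's finite sums theorem, even for two colours, is equivalent over $\mathsf{RCA}_0$ to the existence of $\omega$-jumps. This closes the gap left by Blass, Hirst and Simpson in 1987. We construct a computable 2-colouring such that the jump of every solution computes every arithmetical set. In particular, Hindman's theorem fails in the $\omega$-model of arithmetical sets, and it proves the consistency of Peano arithmetic.

## 1. Introduction

For a set $H$ of positive integers, let $\mathrm{FS}(H)$ be the set of sums of nonempty finite subsets of $H$. Hindman's theorem $\mathsf{HT}$ [7] says that for every finite colouring of the positive integers there is an infinite $H$ with $\mathrm{FS}(H)$ monochromatic. We call $H$ a *solution*. The restriction to two colours is $\mathsf{HT}_2$. The system $\mathsf{ACA}_0^+$ is $\mathsf{ACA}_0$ together with the assertion that every set $X$ has an $\omega$-jump $X^{(\omega)}$.

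### Previous results

Blass, Hirst and Simpson [1] proved
$$\mathsf{RCA}_0+\mathsf{HT}_2\vdash\mathsf{ACA}_0\qquad\text{and}\qquad \mathsf{ACA}_0^+\vdash\mathsf{HT}.$$
Determining the strength of $\mathsf{HT}$ between these bounds is a long-standing problem of reverse mathematics [5, 6].

Liao [10] constructed a computable colouring with no $\Pi^0_3$ solution. Liu and Patey [11] proved that every arithmetical colouring has a solution that does not compute $\emptyset^{(\omega)}$. They note that this leaves open whether several applications of $\mathsf{HT}$ yield $\mathsf{ACA}_0^+$. It was not known whether every computable colouring has an arithmetical solution.

Our starting point was the study of first-order consequences of Ramsey-type theorems by Fiori-Carones, Kołodziejczyk, Wong and Yokoyama [4]. Their motivating question, whether $\mathsf{RT}^2_2$ is $\Pi^1_1$-conservative over $\mathsf{RCA}_0+\mathsf B\Sigma^0_2$, has recently been answered positively by Hwang, as reported in [12]. We determine the first-order consequences of Hindman's theorem by determining its exact strength. The methods of [4] are not used.

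### New results

**Theorem 1.** *Over $\mathsf{RCA}_0$, the statements $\mathsf{HT}_2$, $\mathsf{HT}$ and $\mathsf{ACA}_0^+$ are equivalent.*

**Theorem 2.** *For every set $X$ there is an $X$-computable 2-colouring of the positive integers such that every solution $H$ satisfies*
$$X^{(n)}\le_T (H\oplus X)'\quad\text{for all }n,$$
*and hence $X^{(\omega)}\le_T(H\oplus X)'''$. In particular, some computable 2-colouring has no arithmetical solution.*

The iterated Hindman theorem $\mathsf{IHT}$ says that for every sequence $(c_k)$ of 2-colourings there is an increasing sequence $(x_i)$ such that each $\mathrm{FS}(\{x_i:i\ge k\})$ is $c_k$-monochromatic. The Auslander–Ellis theorem says that every point of a compact metric dynamical system is proximal to a uniformly recurrent point.

**Corollary 3.**

1. *$\mathsf{RCA}_0+\mathsf{HT}_2$ proves the consistency of Peano arithmetic.*
2. *$\mathsf{HT}_2$ and $\mathsf{IHT}$ are equivalent over $\mathsf{RCA}_0$.*
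3. *The Auslander–Ellis theorem is equivalent to $\mathsf{ACA}_0^+$ over $\mathsf{ACA}_0$.*

### The idea

We colour finite sets and use unions in place of sums. As in [1], the colouring adds up contributions from the gaps between consecutive elements.

Let $a(i)$ be computable rationals converging to a small real $\eta$ that codes the halting set. Put $S(F)=-\sum_{i\in F,\ i<\max F}a(i)$. If $\max E<\min F$, then
$$S(E\cup F)=S(E)+S(F)-a(\max E).$$
So if $S(b_n)$ tends to $y$ on the circle, a union of $L$ late blocks $b_n$ has value close to $\eta+L(y-\eta)$. A finite colouring of the circle can therefore force $y=\eta$.

To gain another jump, we would like the contribution of $i$ to be computed by reading $\eta$ from $S(F\cap(i,\infty))$. The obstacle is that appending $F$ to $E$ changes all the readings inside $E$, by about $\eta-a(\max E)$. This error tends to zero at no computable rate, and $E$ may be arbitrarily long.

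The main new ingredient is a family of decoders whose outputs change by a summable amount under these particular errors (Lemma 6). At least one decoder reads the correct set, and each of the others still reads some fixed set (Lemma 7). We run all the decoders at every step. This produces a tree of circle-valued coordinates, one branch of which carries the iterated jumps. A single 2-colouring controls the whole tree.

### Conventions

Sections 2–6 are carried out in $\mathsf{ACA}_0$; see [13] for background. All inductions there are on arithmetical formulas with set parameters.

Sets are identified with their characteristic functions, and $\sigma|m$ is the initial segment of $\sigma$ of length $m$. For a real $x$, let $\|x\|$ be its distance to $\mathbb Z$ and $\|x\|_2$ its distance to $2\mathbb Z$. A *block sequence* is an infinite sequence of nonempty finite sets $b_n\subseteq\mathbb N$ with $\max b_n<\min b_{n+1}$.

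## 2. A form of the jump

We use Dekker's true stages [2] to present the jump in a convenient form.

**Lemma 4.** *There is a primitive recursive map sending each binary string $\sigma$ to a set $W(\sigma)\subseteq[0,|\sigma|)$ with the following properties, where $W(Z)=\bigcup_mW(Z|m)$.*

- **(W1)** *If $\sigma\subseteq\tau$, then $W(\sigma)\subseteq W(\tau)$.*
- **(W2)** *If $\sigma\subseteq\tau$, $t<|\sigma|$ and $t\in W(\tau)\setminus W(\sigma)$, then $[t,|\sigma|)\subseteq W(\tau)$.*
- **(W3)** *$Z'$ is computable from $W(Z)$, uniformly in $Z$.*

*Proof.* Let $A(\sigma)$ consist of all odd numbers and all $2e$ such that $e<|\sigma|$ and $\Phi_e^\sigma(e)$ halts within $|\sigma|$ steps. Define recursively
$$f(\sigma)=\min\bigl(A(\sigma)\setminus\{f(\sigma|r):r<|\sigma|\}\bigr).$$
Then $s\mapsto f(Z|s)$ enumerates, without repetition, the odd numbers and the numbers $2e$ with $e\in Z'$.

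Say that $s\le|\sigma|$ *looks true at* $\sigma$ if $f(\sigma|r)>f(\sigma|s)$ whenever $s<r\le|\sigma|$. Let $\#\sigma$ be the number with binary expansion $1\sigma$. Thus $\#\sigma>|\sigma|$, and longer strings have larger codes. Put
$$W(\sigma)=[0,|\sigma|)\setminus\{\#(\sigma|s): s\text{ looks true at }\sigma\}.$$

For (W1), suppose $t<|\sigma|$ and $t=\#(\tau|s)$, where $s$ looks true at $\tau$. Then $s<|\sigma|$ and $s$ looks true at $\sigma$, so $t\notin W(\sigma)$.

For (W2), write $t=\#(\sigma|s)$, where $s$ looks true at $\sigma$ but not at $\tau$. There is $r$ with $|\sigma|<r\le|\tau|$ and $f(\tau|r)<f(\sigma|s)$. If $\#(\tau|s')\in[t,|\sigma|)$, then $s\le s'<|\sigma|$. Hence $f(\tau|s')\ge f(\sigma|s)>f(\tau|r)$, so $s'$ does not look true at $\tau$.

For (W3), call $s$ *true* if $f(Z|r)>f(Z|s)$ for all $r>s$. There are infinitely many true $s$, and the complement of $W(Z)$ is $\{\#(Z|s):s\text{ true}\}$. Given $e$, use $W(Z)$ to find $Z|s$ with $s$ true and $f(Z|s)>2e$. Then $e\in Z'$ if and only if $2e=f(Z|r)$ for some $r<s$. ∎

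## 3. Coding into the circle

A *node of length $m$* is a pair $\alpha=(\sigma,\pi)$, where $\sigma$ is a binary string of length $m$ and
$$W(\sigma)\subseteq\pi\subseteq[0,m).$$
One may think of $\pi$ as a prediction of $W(Z)\cap[0,m)$ for some $Z$ extending $\sigma$. We also allow $m=\infty$. For $l\le m$, the restriction $\alpha|l=(\sigma|l,\pi\cap[0,l))$ is a node, by (W1). For a string or set $\sigma$, write
$$\sigma^*=(\sigma,W(\sigma)).$$

Put
$$N_m=100\cdot4^m,\qquad \rho_m=\frac2{(N_m+1)!},\qquad R_m=\frac{2(m+1)^2}{\rho_m}.$$
Then $\rho_{m+1}\le\rho_m/2$ and $7\rho_0<1/100$, and each $R_m$ is an integer greater than $1$.

There are at most $4^m$ nodes of length $m$. Fix a primitive recursive injection $\iota$ that sends the nodes of each finite length $m\ge1$ into the integers of $(N_{m-1},N_m]$. For a node $\alpha$ of length $m\le\infty$, define
$$h(\alpha)=\sum_{l=1}^{m}\frac1{\iota(\alpha|l)!}.$$
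For every finite $l\le m$,
$$0\le h(\alpha)-h(\alpha|l)\le\rho_l. \tag{1}$$
In particular, $0\le h(\alpha)\le\rho_0$. For fixed $l$ we have $(Z|M)^*|l=Z^*|l$ for all large $M$. Hence
$$\lim_{M\to\infty}h((Z|M)^*)=h(Z^*). \tag{2}$$

A *combination of length $m$* is a formal sum $v=\sum n_\alpha\alpha$ of nodes of finite length $m$, with integer coefficients. Put $|v|=\sum|n_\alpha|$. The *support* of $v$ is $\{\alpha:n_\alpha\ne0\}$. We extend $h$ and restriction linearly to combinations.

**Lemma 5.** *Let $v$ be a combination of length $m\ge1$. If $|v|\le10m$ and $\|h(v)\|\le10m\rho_m$, then $v=0$.*

*Proof.* Suppose $v\ne0$. Choose $\alpha$ in its support with $u=\iota(\alpha)$ largest. Every other factorial occurring in $h(v)$ divides $(u-1)!$. So $u!\,h(v)$ is an integer congruent to $n_\alpha$ modulo $u$.

Since $0<|n_\alpha|\le10m<u$, this integer is not divisible by $u$, and hence not by $u!$. Therefore
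$$\|h(v)\|\ge\frac1{u!}\ge\frac1{N_m!}=\frac{N_m+1}2\,\rho_m>10m\rho_m.\qquad∎$$

## 4. The decoders

A *$k$-swap* is a combination $(\sigma,\pi)-(\sigma,\pi')$ of two nodes with the same string $\sigma$ and with $\pi\cap[0,k)=\pi'\cap[0,k)$. Negatives and restrictions of $k$-swaps are $k$-swaps. The linear extension of the map
$$\mu_k(\sigma,\pi)=(\sigma,\pi\cap[0,k)),$$
with values in formal sums of pairs, sends every $k$-swap to zero.

A *$(k,t)$-witness of length $m$* consists of:

- a node $\alpha=(\sigma,\pi)$ of length $m$ with $t\in W(\sigma)$, called its *head*;
- a list $e_1,\dots,e_r$ of $k$-swaps of length $m$, where $r\ge0$.

Its *value* is $v=\alpha+e_1+\dots+e_r$, and its *cost at* a real $\theta$ is
$$r+\frac{\|\theta-h(v)\|}{\rho_m}.$$
For every $l\le m$ we have
$$\mu_k(v|l)=\mu_k(\alpha|l). \tag{3}$$
In particular, $v|l$ determines $\sigma|l$.

Define $p^k_t(i,j,\theta)\in[0,1]$ to be the maximum of $0$ and all the numbers
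$$1-\frac{\text{cost of }w\text{ at }\theta}{R_i},$$
where $w$ ranges over the $(k,t)$-witnesses whose length lies in $[R_i,j]$. Only the finitely many such witnesses with fewer than $R_i$ swaps matter. So on rational $\theta$ this is a rational-valued primitive recursive function of all its arguments.

We regard $p^k_t(i,j,\theta)$ as the answer of decoder $k$ to the question whether $t\in W(Z)$, when $\theta$ is near $h(Z^*)$.

**Lemma 6 (stability).** *Suppose that $j\le M$, that $W(Z|M)$ and $W(Z)$ agree below $k$, and that*
$$\bigl\|\theta'-\theta-h(Z^*)+h((Z|M)^*)\bigr\|\le7\rho_j.$$
*Then $|p^k_t(i,j,\theta')-p^k_t(i,j,\theta)|\le9/R_i$ for all $i$ and $t$.*

*Proof.* For $m\le j$, the combination $e=Z^*|m-(Z|M)^*|m$ is a $k$-swap. By (1),
$$\|\theta'-\theta-h(e)\|\le7\rho_j+\rho_m\le8\rho_m.$$
Appending $e$ to a witness of length $m$ thus gives a witness whose cost at $\theta'$ is at most $9$ more than the original cost at $\theta$. Appending $-e$ gives the reverse comparison. ∎

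In the next lemma, no relation is assumed between $j_n$ and the rate of convergence of $\theta_n$.

**Lemma 7 (decoding).** *Suppose that $\|\theta_n-h(Z^*)\|\to0$, that $j_n\to\infty$, and that all the limits*
$$P^k_t(i)=\lim_n p^k_t(i,j_n,\theta_n)$$
*exist. Put $Z^k=\{t:P^k_t(i)>0\text{ for some }i\}$. Then:*

**(a)** *For every $k$ there is $C$ such that $|P^k_t(i)-Z^k(t)|\le C/R_i$ for all $i$ and $t$.*

**(b)** *For some $k$, we have $Z^k=W(Z)$.*

*Proof.* **Step 1: elements of $W(Z)$.** Let $t\in W(Z)$. Given $k$ and $i$, fix $m\ge R_i$ with $t\in W(Z|m)$. The node $Z^*|m$, with no swaps, is a $(k,t)$-witness. By (1), its cost at $\theta_n$ has limit at most $1$. Hence
$$P^k_t(i)\ge1-1/R_i>0. \tag{4}$$
So $W(Z)\subseteq Z^k$. Call the elements of $Z^k\setminus W(Z)$ *$k$-false*.

**Step 2: witnesses for false elements.** Let $t$ be $k$-false. Choose $i$ with $P^k_t(i)>0$ and put $B=R_i$. For every large $n$ there is a $(k,t)$-witness of some length $m_n\in[B,j_n]$ whose cost at $\theta_n$ is less than $B$. Take the one with least code. Let $(\sigma_n,\pi_n)$ be its head and $v_n$ its value.

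It has fewer than $B$ swaps, so $|v_n|<2B$. The cost bound and (1) then give
$$\|\theta_n-h(v_n|l)\|\le3B\rho_l\qquad(B\le l\le m_n). \tag{5}$$
We claim that
$$m_n\to\infty,\qquad \sigma_n\to Z,\qquad \pi_n\cap[0,k)=W(Z)\cap[0,k)\ \text{ for all large }n. \tag{6}$$

Fix $l\ge\max(B,k)$. Take $n$ so large that $\|\theta_n-h(Z^*)\|\le\rho_l$, and put $l'=\min(l,m_n)\ge B$. By (1) and (5), the combination $u=v_n|l'-Z^*|l'$ satisfies
$$|u|\le2B,\qquad\|h(u)\|\le(3B+2)\rho_{l'}.$$
Lemma 5 gives $u=0$. By (3), $\sigma_n|l'=Z|l'$.

If $m_n\le l$, this makes $\sigma_n$ an initial segment of $Z$. Then $t\in W(\sigma_n)\subseteq W(Z)$, a contradiction. So $m_n>l$ and $v_n|l=Z^*|l$. Since $l$ can be arbitrarily large, (6) follows from (3).

**Step 3: proof of (a).** If $t\notin Z^k$, then $P^k_t(i)=0$ for all $i$. The elements of $W(Z)$ are covered by (4). It remains to find one constant for all $k$-false numbers, if there are any.

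Apply Step 2 to the least $k$-false number $t$. Let $t'\ge t$, and fix $l>t'$. For large $n$, the string $\sigma_n$ extends $Z|l$, and $t\in W(\sigma_n)\setminus W(Z|l)$. By (W2), $t'\in W(\sigma_n)$. Thus the chosen $(k,t)$-witnesses are eventually also $(k,t')$-witnesses.

Their lengths tend to infinity and their costs are less than $B$. So $P^k_{t'}(i')\ge1-B/R_{i'}$ for every $i'$. This proves (a) with $C=B$.

**Step 4: proof of (b).** Suppose instead that there is a $k$-false number for every $k$. Fix a $0$-false number $t$, with data $B,m_n,\sigma_n,v_n$ from Step 2.

*Claim. Let $k>t$ and let $t'$ be $k$-false. For all large $n$, the support of $v_n$ contains a node $(\tau,\pi)$ such that the least element of $\pi\mathbin\triangle W(Z)$ lies in $[k,t']$.*

Let $B',m'_n,\sigma'_n,\pi'_n,v'_n$ be the data from Step 2 for $k$ and $t'$. Take $n$ large and put $l=\min(m_n,m'_n)$. By (6), we may assume $l\ge\max(B,B',k)$. By (5),
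$$\bigl\|h(v_n|l-v'_n|l)\bigr\|\le3(B+B')\rho_l\le6l\rho_l.$$
Also $|v_n|+|v'_n|<2B+2B'\le4l$. Lemma 5 gives $v_n|l=v'_n|l$, and therefore $\sigma_n|l=\sigma'_n|l$ by (3).

If $m_n\le m'_n$, then
$$t\in W(\sigma_n)\subseteq W(\sigma'_n)\subseteq\pi'_n.$$
Since $t<k$, (6) gives $t\in W(Z)$, a contradiction.

So $m'_n<m_n$ and $v_n|m'_n=v'_n$. By (3) and (6),
$$\mu_k(v_n|m'_n)=\bigl(\sigma'_n,\ W(Z)\cap[0,k)\bigr).$$
Some node $(\tau,\pi)$ in the support of $v_n$ must contribute to this term. For that node, $\tau$ extends $\sigma'_n$, and $\pi$ agrees with $W(Z)$ below $k$. On the other hand,
$$t'\in W(\sigma'_n)\subseteq W(\tau)\subseteq\pi,$$
while $t'\notin W(Z)$. This proves the claim. In particular, $t'\ge k$.

Now put $k_1=t+1$. Recursively let $t_s$ be the least $k_s$-false number and put $k_{s+1}=t_s+1$. The intervals $[k_s,t_s]$ for $1\le s\le2B$ are pairwise disjoint. For large $n$, the claim therefore gives $2B$ distinct nodes in the support of $v_n$. This contradicts $|v_n|<2B$. ∎

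## 5. The colouring

Fix a set $X$. For each $i$, define $G_i:[0,1]^i\to[0,1]$ by
$$G_i(x_0,\dots,x_{i-1})=\sum_{\sigma\in2^i}h(\sigma^*)\prod_{\sigma(t)=1}x_t\prod_{\sigma(t)=0}(1-x_t).$$
This function is affine in each variable and takes values in $[0,1]$. Hence
$$G_i(\sigma)=h(\sigma^*)\ \text{ for }\sigma\in2^i,\qquad |G_i(x)-G_i(x')|\le\sum_{t<i}|x_t-x'_t|. \tag{7}$$

Arrange $\mathbb N$ as a tree with root $0$, in which the *$k$-th child* of $d$ is $\langle d,k\rangle+1$. Here $\langle\cdot,\cdot\rangle$ is Cantor's pairing function, so every $c>0$ has a unique parent, which is smaller than $c$.

For nonempty finite $F\subseteq\mathbb N$, write $F_{>i}=F\cap(i,\infty)$. Define rationals $q_{c,t}(i,F)$ and $S_c(F)$ by recursion on $c$:
$$q_{c,t}(i,F)=\begin{cases}X(t)&\text{if }c=0,\\[2pt] p^k_t\bigl(i,\min F,S_d(F)\bigr)&\text{if $c$ is the $k$-th child of $d$,}\end{cases}$$
$$S_c(F)=-\sum_{i\in F,\ i<\max F}G_i\bigl(q_c(i,F_{>i})\bigr), \tag{8}$$
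where $q_c(i,F)$ denotes the vector $(q_{c,t}(i,F))_{t<i}$.

**Definition of $\chi_X$.** Given $F$, find the least $c\le\min F$ with $\|S_c(F)\|\ge1/4$, and put
$$\chi_X(F)=\lfloor S_c(F)\rfloor\bmod2.$$
If there is no such $c$, put $\chi_X(F)=0$.

The colouring $\chi_X$ is primitive recursive in $X$.

## 6. Monochromatic block sequences

**Proposition 8.** *Let $(b_n)$ be a block sequence all of whose nonempty finite unions have the same $\chi_X$-colour. There are a subsequence, again written $(b_n)$, and a sequence of sets $(Z_c)_{c\in\mathbb N}$ such that:*

1. *$Z_0=X$;*
2. *every $d$ has a child $c$ with $Z_c=W(Z_d)$;*
3. *$\|S_c(b_n)-h(Z_c^*)\|\to0$ for every $c$.*

The proof occupies this section.

### Choosing the subsequence

Sequential compactness of countable products of compact intervals is provable in $\mathsf{ACA}_0$ [13, §III.2]. Pass to a subsequence along which, for all $c,i,t$,
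$$S_c(b_n)\to y_c\pmod2,\qquad q_{c,t}(i,b_n)\to Q_{c,t}(i).$$
By arithmetical comprehension, define simultaneously for all $c$ and $M$
$$Z_c=\{t:\exists i\ Q_{c,t}(i)>0\},\qquad \eta_c=h(Z_c^*),\qquad \eta_{c,M}=h((Z_c|M)^*).$$
These definitions involve no recursion along the tree. Clearly $Z_0=X$. By (2), $\eta_{c,M}\to\eta_c$ as $M\to\infty$.

Now thin the sequence once more, writing $M_n=\max b_n$, so that whenever $c\le n<n'$,
$$\|S_c(b_{n'})-y_c\|_2\le\rho_{M_n},\qquad|\eta_{c,M_{n'}}-\eta_c|\le\rho_{M_n}, \tag{9}$$
$$|q_{c,t}(M_n,b_{n'})-Q_{c,t}(M_n)|\le1/R_{M_n}\qquad(t<M_n). \tag{10}$$
Once $b_n$ has been chosen, these finitely many requirements hold for all sufficiently late blocks. So the thinning is arithmetical in the data already constructed.

Let $U_n$ be the set of nonempty finite unions of blocks $b_{n'}$ with $n'>n$. Call $c$ *additive* if, for all sufficiently large $n$, every nonempty final segment $E$ of $b_n$, and every $F\in U_n$,
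$$\bigl|S_c(E\cup F)-S_c(E)-S_c(F)+\eta_{c,M_n}\bigr|\le\rho_{\min E}. \tag{11}$$
Call $c$ *good* if it is additive and $y_c-\eta_c\in\mathbb Z$. Each of these properties is expressed by a single arithmetical formula in $c$, with the sequences above as parameters.

### Every coordinate is good

**Lemma 9.** *If $c$ is additive, then for all sufficiently large $n$, all $L\ge1$, and every union $F\in U_n$ of exactly $L$ blocks,*
$$\bigl\|S_c(F)-\eta_c-L(y_c-\eta_c)\bigr\|_2\le6\rho_{M_n}.$$
*In particular, if $c$ is good, then $\|S_c(F)-\eta_c\|\le6\rho_{M_n}$ for all large $n$ and all $F\in U_n$.*

*Proof.* Choose $n_0\ge c$ such that (11) holds for $n\ge n_0$. We use induction on $L$, for all $n\ge n_0$ at once. The case $L=1$ is (9).

For $L>1$, write $F=b_{n'}\cup F'$ with $n'>n$ and $F'\in U_{n'}$. By (11), $S_c(F)$ is within $\rho_{M_n}$ of
$$S_c(b_{n'})-\eta_{c,M_{n'}}+S_c(F').$$
By (9), the first two terms together are within $2\rho_{M_n}$ of $y_c-\eta_c$, modulo $2$. By induction, the last term is within $6\rho_{M_{n'}}\le3\rho_{M_n}$ of $\eta_c+(L-1)(y_c-\eta_c)$, modulo $2$. Adding the errors gives the bound. ∎

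**Lemma 10.** *The root is additive. If $d$ is good, then every child of $d$ is additive, and some child $c$ satisfies $Z_c=W(Z_d)$.*

*Proof.* Let $E$ be a nonempty final segment of $b_n$, let $F\in U_n$, and put $M=M_n$. By (7) and (8), the expression inside the absolute value in (11) equals
$$\Bigl[G_M(Z_c|M)-G_M\bigl(q_c(M,F)\bigr)\Bigr]+\sum_{i\in E,\ i<M}\Bigl[G_i\bigl(q_c(i,E_{>i})\bigr)-G_i\bigl(q_c(i,E_{>i}\cup F)\bigr)\Bigr]. \tag{12}$$
For $c=0$ every bracket vanishes, so the root is additive.

Suppose $d$ is good. Then $\|S_d(b_n)-h(Z_d^*)\|\to0$. So Lemma 7 applies with
$$Z=Z_d,\qquad\theta_n=S_d(b_n),\qquad j_n=\min b_n.$$
If $c$ is the $k$-th child of $d$, then in the notation of that lemma $P^k_t(i)=Q_{c,t}(i)$ and $Z^k=Z_c$. Part (b) gives a child with $Z_c=W(Z_d)$.

Now let $c$ be any child of $d$, say the $k$-th. Part (a) gives a constant $C\ge0$ with
$$|Q_{c,t}(i)-Z_c(t)|\le C/R_i\qquad\text{for all }i,t. \tag{13}$$

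For large $n$, the sets $W(Z_d|M_n)$ and $W(Z_d)$ agree below $k$. Also, by (11) and Lemma 9 for $d$, every nonempty final segment $D$ of $b_n$ and every $F\in U_n$ satisfy
$$\bigl\|S_d(D\cup F)-S_d(D)-\eta_d+\eta_{d,M_n}\bigr\|\le\rho_{\min D}+6\rho_{M_n}\le7\rho_{\min D}.$$
Apply Lemma 6 with $j=\min D=\min(D\cup F)$. For all large $n$, all such $D$ and $F$, and all $i,t$, we obtain
$$|q_{c,t}(i,D\cup F)-q_{c,t}(i,D)|\le9/R_i. \tag{14}$$

We now bound (12) for large $n$. By (7) and (14) with $D=E_{>i}$, the bracket indexed by $i<M$ has absolute value at most $9i/R_i$.

For the first bracket, let $b_{n'}$ be the first block of $F$. If $F\ne b_{n'}$, apply (14) at index $n'$ with $D=b_{n'}$. In either case,
$$|q_{c,t}(M,F)-q_{c,t}(M,b_{n'})|\le9/R_M.$$
Together with (10) and (13), this gives
$$|q_{c,t}(M,F)-Z_c(t)|\le(10+C)/R_M\qquad(t<M).$$
By (7), the first bracket has absolute value at most $(10+C)M/R_M$.

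Once $\min b_n\ge10+C$, the absolute value of (12) is therefore at most
$$\sum_{i\in E}\frac{i^2}{R_i}\le\frac12\sum_{i\ge\min E}\rho_i\le\rho_{\min E}.$$
So $c$ is additive. ∎

Monochromaticity is used only in the next lemma.

**Lemma 11.** *Every $c$ is good.*

*Proof.* We use arithmetical induction. Suppose every $d<c$ is good. By Lemma 10, $c$ is additive. Suppose for a contradiction that $g=y_c-\eta_c$ is not an integer.

Consider the positive multiples of $g$ modulo $2$. If $g$ is irrational, they are dense. If $g$ is rational, they form a cyclic group of order at least $3$. Such a group contains a point of $[1/3,2/3]$, and also its negative. In either case there are $L_0,L_1\ge1$ with
$$L_0g\in(0.3,\,0.7),\qquad L_1g\in(1.3,\,1.7)\pmod2.$$

Take $n\ge c$ so large that Lemma 9 applies to all $d\le c$. For $\varepsilon=0,1$, let $F_\varepsilon\in U_n$ be a union of $L_\varepsilon$ blocks. Then $\min F_\varepsilon\ge c$. Since $0\le\eta_d\le\rho_0$ for every $d$, and $7\rho_0<1/100$, Lemma 9 gives
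$$\|S_d(F_\varepsilon)\|<\frac1{100}\quad(d<c),\qquad\|S_c(F_\varepsilon)-L_\varepsilon g\|_2<\frac1{100}.$$
So $c$ is the coordinate selected in the definition of $\chi_X(F_\varepsilon)$, and $\chi_X(F_\varepsilon)=\varepsilon$. This contradicts monochromaticity. ∎

Lemma 11 gives part 3 of Proposition 8, and Lemmas 10 and 11 give part 2. Part 1 was noted above. This proves the proposition. ∎

## 7. Proofs of the main results

We use the standard translation from sums to unions. Colour the positive integer $\sum_{i\in F}2^i$ by $\chi_X(F)$, and call this colouring $\hat\chi_X$.

Every solution $H$ for $\hat\chi_X$ computes a block sequence satisfying the hypothesis of Proposition 8. Indeed, suppose the blocks chosen so far lie below $M$. Among any $2^M$ unused elements of $H$, some nonempty subset has sum divisible by $2^M$. Take the set of binary digit positions of that sum as the next block. Finite unions of the resulting blocks correspond to elements of $\mathrm{FS}(H)$.

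**Proof of Theorem 1.** By [1], $\mathsf{ACA}_0^+$ implies $\mathsf{HT}$, which trivially implies $\mathsf{HT}_2$.

Work in $\mathsf{RCA}_0+\mathsf{HT}_2$. By [1], we have $\mathsf{ACA}_0$. Given $X$, apply $\mathsf{HT}_2$ to $\hat\chi_X$, and then apply Proposition 8 to obtain $(Z_c)$.

The function sending $d$ to its least child $c$ with $Z_c=W(Z_d)$ is arithmetical in this sequence, so it exists. Iterating it from $0$ gives a sequence $(c_l)$ with
$$Z_{c_0}=X,\qquad Z_{c_{l+1}}=W(Z_{c_l}).$$

By (W3) and the uniformity of the jump, there is a primitive recursive function $\kappa$ such that $Y=\Phi_e^Z$ implies $Y'=\Phi_{\kappa(e)}^{W(Z)}$. Let $e_0$ be an index of the identity functional, and put $e_{l+1}=\kappa(e_l)$.

By arithmetical induction, each $\Phi_{e_l}^{Z_{c_l}}$ is the characteristic function of a set $Y_l$, with $Y_0=X$ and $Y_{l+1}=Y_l'$. The join of the $Y_l$ exists by comprehension, and it is $X^{(\omega)}$. ∎

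**Proof of Theorem 2.** Let $H$ be a solution for $\hat\chi_X$, and let $(b_n)$ be the $H$-computable block sequence constructed above. Let $x_n\in2^{\mathbb N}$ have as its $c$-th column the binary expansion of the fractional part of $S_c(b_n)$. The sequence $(x_n)$ is computable from $H\oplus X$. Its cluster points are exactly the paths through the infinite tree
$$T=\{\tau:\exists n\ge|\tau|\ (\tau\subset x_n)\},$$
which is computable from $(H\oplus X)'$.

Let $x$ be a path through $T$. Apply Proposition 8 to a subsequence of $(b_n)$ along which $x_n\to x$. By part 3, the $c$-th column of $x$ is a binary expansion of $h(Z_c^*)$.

This real computes $Z_c$. Indeed, by (1) and Lemma 5, for each $m\ge1$ the node $Z_c^*|m$ is the unique node $\alpha$ of length $m$ with $|h(\alpha)-h(Z_c^*)|<2\rho_m$. By parts 1 and 2 and (W3), $x$ therefore computes $X^{(n)}$ for every $n$.

The cone avoidance basis theorem [8] implies that if every path through an infinite $Y$-computable binary tree computes a set $A$, then $A\le_TY$. Hence $X^{(n)}\le_T(H\oplus X)'$ for every $n$.

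Finally, by the relativized theorem of Enderton and Putnam [3], if $Y$ computes every $X^{(n)}$, then $Y''$ computes $X^{(\omega)}$. This gives $X^{(\omega)}\le_T(H\oplus X)'''$. ∎

**Proof of Corollary 3.** Part 1 follows from Theorem 1, since $\mathsf{ACA}_0^+$ proves the consistency of Peano arithmetic using the truth predicate obtained from $\emptyset^{(\omega)}$. Part 2 follows because $\mathsf{IHT}$ implies $\mathsf{HT}_2$ and is provable in $\mathsf{ACA}_0^+$ [1, Theorem 4.13]. Part 3 follows because the Auslander–Ellis theorem is equivalent to $\mathsf{IHT}$ over $\mathsf{ACA}_0$ [9, Theorem 11]. ∎

**Remarks.** Theorem 2 is consistent with the theorem of Liu and Patey [11]. A solution need not compute $\emptyset^{(\omega)}$ itself, and we recover $\emptyset^{(\omega)}$ from three jumps of the solution.

Lemma 11 uses unions of arbitrarily many blocks. The argument therefore does not determine the strength of Hindman's theorem restricted to sums of boundedly many terms.
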